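\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\egz}{\mathsf{s}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{CLAIM}[thm]{Claim}

\begin{document}

\title{Bounding Erd\H{o}s--Ginzburg--Ziv constants using sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The \emph{Erd\H{o}s--Ginzburg--Ziv constant} of $\Z_n^d$ is the least length that forces a sequence to contain $n$ terms with sum zero.
In 1995, Alon and Dubiner asked whether it is at most $C^d n$ for an absolute constant $C$.
We answer this question by proving the bound $\binom{2d}{d}(n-1)+1$ for all $n$ and $d$.
For fixed $d$ and prime $n$, we also replace the error term $o(n)$ in Zakharov's asymptotic formula by a power saving.
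Both proofs rest on \emph{sparsity}.
The first applies a classical counting argument to sparse solutions of a linear system.
The second reduces the problem to an integer program with logarithmically many variables and then applies a proximity bound.
An extension to longer zero-sum subsequences is included.
\end{abstract}

\section{Introduction}

Let $n\ge 2$ and $d\ge 1$ be integers, and write $\Z_n:=\Z/n\Z$.
A sequence in $\Z_n^d$ may contain repeated elements, and ``$k$ terms'' of a sequence always means terms in $k$ different positions.
We study the constant
\[
\egz(\Z_n^d):=\min\left\{\ell:
\begin{array}{l}\text{every sequence of length $\ell$ in $\Z_n^d$}\\
\text{has $n$ terms with sum zero}\end{array}\right\}.
\]
Equivalently, it is the number of points of $\Z^d$ needed to guarantee $n$ of them with an integral centroid.
The letter $p$ always denotes a prime.

Erd\H{o}s, Ginzburg and Ziv~\cite{EGZ} proved that $\egz(\Z_n)=2n-1$, and Reiher~\cite{Reiher} proved that $\egz(\Z_n^2)=4n-3$.
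The first bound that is linear in $n$ in every dimension is due to Alon and Dubiner~\cite{AD95}, who showed that
\begin{equation}\label{eqAD}
\egz(\Z_n^d)\le (c\,d\log d)^d\cdot n
\end{equation}
for $d\ge2$ and an absolute constant $c$.
They asked whether $(c\,d\log d)^d$ can be replaced by $C^d$ for an absolute constant $C$.

Later work has treated two regimes separately.
In the first, the modulus is fixed and $d$ is large.
After the solution of the cap set problem~\cite{CLP,EG}, bounds in this regime were obtained by Naslund~\cite{Naslund} and by Fox and Sauermann~\cite{FS}.
Sauermann~\cite{Sauermann} proved that $\egz(\Z_p^d)\le C_p(2\sqrt p)^d$, and Sauermann and Zakharov~\cite{SZ} improved this to
\begin{equation}\label{eqSZ}
\egz(\Z_n^d)\le D_{\epsilon,n}\cdot (C_\epsilon\, n^{\epsilon})^d\qquad\text{for every }\epsilon>0.
\end{equation}
The base of the exponential in~\eqref{eqSZ} still grows with $n$.

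In the second regime, $d$ is fixed and $p$ is large.
Let $w=w(\Z_p^d)$ be the largest size of a set $X\subseteq\Z_p^d$ such that $p$ elements of $X$, repetition allowed, sum to zero only if they are all equal.
Taking $p-1$ copies of each element of $X$ gives
\begin{equation}\label{eqWeak}
\egz(\Z_p^d)\ge w\cdot(p-1)+1.
\end{equation}
Zakharov~\cite{Zakharov} proved that $w\le\binom{2d-1}{d}+1$ and that
\begin{equation}\label{eqZ}
\egz(\Z_p^d)=wp+o(p)\qquad\text{for fixed $d$ and $p\to\infty$}.
\end{equation}
This answers the question of Alon and Dubiner for primes that are very large in terms of $d$.

Regarding lower bounds, Harborth~\cite{Harborth} observed that $\egz(\Z_n^d)\ge 2^d(n-1)+1$.
For odd $n$, a construction of Edel~\cite{Edel} gives $96^{\lfloor d/6\rfloor}(n-1)+1$, where $96^{1/6}>2.139$.
Thus, exponential growth in $d$ is necessary.
To our knowledge, \eqref{eqAD} has remained the best bound of the form $f(d)\cdot n$ that holds for all $n$.

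\subsection{Statement of Results and Outline of the Proofs}

Our first main result answers the question of Alon and Dubiner with $C=4$.

\begin{thm}\label{thmMain}
For all $n\ge2$ and $d\ge1$,
\[
\egz(\Z_n^d)\le\binom{2d}{d}(n-1)+1<4^d\, n.
\]
\end{thm}

For $d=1$ this is the Erd\H{o}s--Ginzburg--Ziv theorem, and for $d=2$ it is the bound $6n-5$ from~\cite{AD93}.
The theorem applies to every abelian group of exponent $n$ and rank $d$, because such a group embeds in $\Z_n^d$.
The optimal base, which lies between $2.139$ and $4$, remains undetermined.

Our second main result sharpens~\eqref{eqZ}.

\begin{thm}\label{thmPower}
For every $d\ge1$ there exists $\gamma=\gamma(d)>0$ such that
\[
\egz(\Z_p^d)=w(\Z_p^d)\cdot p+O_d(p^{1-\gamma}).
\]
\end{thm}

The exponent $\gamma$ is computable but very small, and we do not optimize it.

Our strategy for Theorem~\ref{thmPower} comes from integer programming.
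Lee, Paat, Stallknecht and Xu~\cite{LPSX} removed the number of variables from the proximity bound of Cook et al.~\cite{Cook} by running the classical proof on the union of the supports of sparse solutions.
We adapt this strategy, although we need none of their theorems.

The proof of Theorem~\ref{thmMain} has a similar shape: there, the classical argument is the proof of the Erd\H{o}s--Ginzburg--Ziv theorem that sums over all $p$-subsets of $2p-1$ terms; see~\cite{AD93}.
We replace the $2p-1$ terms by $2p-1$ disjointly supported basic solutions of one linear system over $\Z_p$.
The number of equations, and hence the size of each support, is at most
\[
S_t:=\bigl|\{\alpha\in\{0,\dotsc,p-1\}^d:\alpha_1+\dotsb+\alpha_d<t\}\bigr|\le\binom{d+t-1}{d}
\]
for a suitable positive integer $t$.
We find the zero-sum in the union of these supports.

\begin{lem}\label{lemGeneric}
If $t$ is an integer with $pt>d(p-1)$, then
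\[
\egz(\Z_p^d)\le 2(p-1)\cdot S_t+1.
\]
\end{lem}

The linear system is built from the augmentation ideal of the group ring, whose nilpotency was used by Olson~\cite{Olson}.
The count $S_t$ is familiar from the cap set method~\cite{CLP,EG,Naslund,Zakharov} and from Petrov's formulation of that method in group rings~\cite{Petrov}.
That method alone yields zero-sums in which terms may be reused.
The disjoint supports are what prevent this.

For Theorem~\ref{thmPower}, we regard a zero-sum as a solution of an integer program whose variables are multiplicities.
The next lemma provides a fractional solution together with nearby integer solutions.
A \emph{probability vector} is a nonnegative real vector with coordinate sum one.

\begin{lem}\label{lemProx}
For every $d$ there exists $C=C(d)\ge1$ with the following property.
Let $R\ge2$, $p>R^C$ and $r\le R$.
Let $g_1,\dotsc,g_r\in\Z_p^d$, and let $u_1,\dotsc,u_r\ge0$ have sum at least $w$.
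Then there exist $g\in\Z_p^d$ and a probability vector $y^*\in\R^r$, with support $U$, such that
\[
R^{-C}\le y^*_i\le u_i+1/R\qquad\forall~i\in U,
\]
and for every $x\in\Z$ there exists $v\in\Z^U$ satisfying
\[
\sum_{i\in U}v_i=x,\qquad \sum_{i\in U}v_ig_i=xg,\qquad
|v_i-xy^*_i|\le \frac pR\cdot y^*_i\quad\forall~i\in U.
\]
\end{lem}

Lemma~\ref{lemProx} requires the number of variables to be at most a small power of $p$, whereas a sequence can have more than $p$ different elements.
We close this gap with a sparsity theorem.
Call a sequence $B$ \emph{$\tau$-flexible with center $g\in\Z_p^d$} if, for every integer $x$ with $\tau\le x\le|B|-\tau$, the vector $xg$ is a sum of $x$ terms of $B$.
Such a sequence can be treated as a single variable.

\begin{thm}\label{thmSparse}
For every $d$ there exists $c\in(0,1/4)$ such that, for all sufficiently large $p$, every sequence in $\Z_p^d$ of length at most $4^dp$ can be partitioned into $O_d(\log p)$ subsequences that are $p^{1-c}$-flexible.
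\end{thm}

Two steps in these proofs are adapted from earlier work.
The fractional solution in Lemma~\ref{lemProx} comes from a version of Zakharov's Helly-type argument~\cite{Zakharov}, which builds on Doignon's theorem~\cite{Doignon}.
The proof of Theorem~\ref{thmSparse} uses the expansion argument of Alon and Dubiner~\cite{AD95}.
We prove both steps in the form that we need.
Sparsity and proximity take the place of the flag decomposition in~\cite{Zakharov}.

\smallskip

For a fixed prime, Lemma~\ref{lemGeneric} gives a base smaller than four.

\begin{cor}\label{corFixed}
We have $\egz(\Z_p^d)\le 2(p-1)\,\Gamma_p^{\,d}+1$, where
\[
\Gamma_p:=\min_{0<z\le1}\frac{1+z+\dotsb+z^{p-1}}{z^{(p-1)/p}}<4.
\]
\end{cor}

For $p=3$, the base $\Gamma_3\approx2.755$ is that of Ellenberg and Gijswijt~\cite{EG}.

Our method also applies to longer zero-sums.
Let $\egz_{kp}(\Z_p^d)$ be the least length that forces $kp$ terms with sum zero.
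Kubertin~\cite{Kubertin} and He~\cite{He} bounded this constant when $k$ is large compared with $d$.
The next bound is aimed at small $k$.

\begin{cor}\label{corLong}
If $1\le k<p$, then
\[
\egz_{kp}(\Z_p^d)\le 2(k+1)\,p\cdot\binom{d+\lfloor 2d/(k+1)\rfloor}{d}.
\]
\end{cor}

For $k\ge2$, the binomial coefficient is at most $(1+O(\log k/k))^d$.
For comparison, the lower bound of Bitz, Griffith and He~\cite{BGH} has base $1+\Omega(1/k)$ when $p$ is large in terms of $k$.

Section~\ref{secSparsity} contains the proofs of Lemma~\ref{lemGeneric}, Lemma~\ref{lemProx} and Theorem~\ref{thmSparse}.
In Section~\ref{secZero} we deduce the two main theorems and the corollaries.
A reader interested only in Theorem~\ref{thmMain} can go to Section~\ref{secZero} directly after the proof of Lemma~\ref{lemGeneric}.

\section{Proofs regarding sparsity and proximity}\label{secSparsity}

Let $\mathcal R$ be the group ring of $\Z_p^d$ over the field $\Z_p$.
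It has the basis $\{[g]:g\in\Z_p^d\}$, with $[g][g']=[g+g']$ and $1=[0]$.
Let $Y_i$ be the basis element of the $i$-th unit vector minus $1$.
Then
\[
\mathcal R=\Z_p[Y_1,\dotsc,Y_d]/(Y_1^p,\dotsc,Y_d^p),
\]
so the ideal $I:=(Y_1,\dotsc,Y_d)$ satisfies
\begin{equation}\label{eqIdeal}
I^{d(p-1)+1}=0\qquad\text{and}\qquad \dim(\mathcal R/I^t)=S_t.
\end{equation}
We write $e_j$ for the $j$-th elementary symmetric polynomial.
If $h_i=1+f_i$ for $i\in\{1,\dotsc,L\}$, then expanding the products gives
\begin{equation}\label{eqExpand}
e_j(h_1,\dotsc,h_L)=\sum_{u=0}^{j}\binom{L-u}{L-j}\,e_u(f_1,\dotsc,f_L).
\end{equation}

\begin{lem}\label{lemBases}
Let $L,t\ge1$, and let $g_1,\dotsc,g_\ell\in\Z_p^d$ with $\ell\ge(L-1)S_t+1$.
There exist $a\in\Z_p^d$, pairwise disjoint sets $H_1,\dotsc,H_L\subseteq\{1,\dotsc,\ell\}$, and coefficients $x_j\in\Z_p$ such that
\[
h_i:=\sum_{j\in H_i}x_j\,[g_j-a]\ \in\ 1+I^t\qquad\forall~i\in\{1,\dotsc,L\}.
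\]
\end{lem}

\begin{proof}
Let $A\in\Z_p^{S_t\times\ell}$ be the matrix whose $j$-th column $A_j$ is the image of $[g_j]$ in $\mathcal R/I^t$.
For $i=1,\dotsc,L-1$ in turn, choose $H_i$ to index a maximal linearly independent set among the columns not yet used.
Each $H_i$ has at most $S_t$ elements, so some index $j_0$ is never used.
Set $H_L:=\{j_0\}$ and $a:=g_{j_0}$.

The column $A_{j_0}$ was available in every round.
Hence, for each $i$, the system $Ax=A_{j_0}$ has a solution supported in $H_i$.
This means that $\sum_{j\in H_i}x_j[g_j]\in[a]+I^t$.
Multiplying by $[-a]$ proves the lemma.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lemGeneric}]
Consider a sequence of length $2(p-1)S_t+1$.
Apply Lemma~\ref{lemBases} with $L=2p-1$, and write $h_i=1+f_i$ with $f_i\in I^t$.
By~\eqref{eqExpand},
\[
e_p(h_1,\dotsc,h_{2p-1})=\sum_{u=0}^p\binom{2p-1-u}{p-1}\,e_u(f_1,\dotsc,f_{2p-1}).
\]
The binomial coefficient equals $(p+1-u)(p+2-u)\dotsm(2p-1-u)/(p-1)!$.
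Modulo $p$, it is one for $u=0$ and zero for $1\le u\le p-1$.
The term with $u=p$ lies in $I^{pt}$, which is zero by~\eqref{eqIdeal}.
Therefore,
\[
e_p(h_1,\dotsc,h_{2p-1})=[0].
\]
The left-hand side is a linear combination of elements $[g_{j_1}+\dotsb+g_{j_p}-pa]$, where $j_1,\dotsc,j_p$ belong to $p$ different sets $H_i$.
One of these elements must be $[0]$.
Its indices are distinct because the sets $H_i$ are disjoint.
As $pa=0$, we have found $p$ terms with sum zero.
\qed
\end{proof}

Lemma~\ref{lemGeneric} with $t=d$ and~\eqref{eqWeak} show that $w\le\binom{2d}{d}<4^d$, which we use below.
We also use the following consequence of the definition of $w$.
If $k>w$ and $a_1,\dotsc,a_k\in\Z_p^d$, then there are integers $n_1,\dotsc,n_k$ with
\begin{equation}\label{eqWeakUse}
0\le n_j<p,\qquad \sum_j n_j=p,\qquad \sum_j n_ja_j=0.
\end{equation}
If two of the $a_j$ coincide, then we give them the coefficients $1$ and $p-1$.

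\begin{proof}[of Lemma~\ref{lemProx}]
For each possible support, we identify the congruences that behave like equations with small integer coefficients.
We satisfy these fractionally, and we satisfy the remaining congruences by rounding.

Set $m:=d+1$, $K_0:=1$ and $K_{j+1}:=(mRK_j)^{m+2}$.
Choose $C=C(d)$ such that
\begin{equation}\label{eqC}
(m+1)!\cdot K_{m+1}^{m+1}\le R^C\qquad\forall~R\ge2.
\end{equation}
Let $A\in\Z_p^{m\times r}$ have the columns $(1,g_i)$.
For a nonempty $U\subseteq\{1,\dotsc,r\}$, let $A_U$ consist of the columns indexed by $U$, and regard $\R^U$ as a coordinate subspace of $\R^r$.
For $\chi\in\Z_p^m$, let $\chi_U\in\Z^U$ be the representative of $\chi^\top A_U$ with entries in $(-p/2,p/2)$.
Define
\[
\rho_j(U):=\dim\operatorname{span}\{\chi\in\Z_p^m:\|\chi_U\|_\infty\le K_j\}.
\]
This number lies in $\{1,\dotsc,m\}$ and is nondecreasing in $j$.
Let $j(U)$ be the least $j\ge0$ with $\rho_{j+1}(U)\le j$.
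Then $1\le j(U)\le m$, and minimality gives
\begin{equation}\label{eqGap}
\rho_{j(U)}(U)=\rho_{j(U)+1}(U)=j(U).
\end{equation}
Let $W_U$ be the real span of the vectors $\chi_U$ with $\|\chi_U\|_\infty\le K_{j(U)}$.
Choose a basis of $W_U$ among these vectors, let $M_U$ be the matrix with these rows, and set $N_U:=\ker M_U\subseteq\R^U$.

\begin{CLAIM}\label{claimSpaces}
The following hold.
\begin{enumerate}
\item[(a)] Every vector in $N_U$ has coordinate sum zero.
\item[(b)] If $U\subseteq U'$, then $N_U\subseteq N_{U'}$.
\item[(c)] $\dim W_U\le m$, and $W_U$ contains every $\chi_U$ with $\|\chi_U\|_\infty\le K_{j(U)+1}$.
\end{enumerate}
\end{CLAIM}
\begin{proof}
The first row of $A$ shows that $W_U$ contains the all-ones vector, which proves (a).
If $U\subseteq U'$, then $\rho_j(U)\ge\rho_j(U')$ for all $j$, so $j(U)\ge j(U')$.
Thus, restriction to $U$ maps $W_{U'}$ into $W_U$, which proves (b).

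By~\eqref{eqC}, up to $m+1$ integer vectors with entries at most $K_{m+1}$ in absolute value are independent over $\R$ if and only if they are independent modulo $p$.
Hence, any family of vectors $\chi_U$ with such entries has the same rank over $\R$ as modulo $p$, and this rank is at most $m$.
By~\eqref{eqGap}, the rank modulo $p$ is the same for the bounds $K_{j(U)}$ and $K_{j(U)+1}$.
This proves (c).
\qed
\end{proof}

Call a probability vector $y$ with support $U$ \emph{admissible} if $y\in\Z^U+N_U$.
Unit vectors are admissible.
Two admissible vectors are \emph{equivalent} if they have the same support $U$ and differ by an element of $N_U$.
There are finitely many equivalence classes because $M_Uy$ is integral and bounded.

We say that $y$ is \emph{generated} by a list $Q$ of probability vectors if $y-y'\in N_{\supp(y)}$ for some $y'\in\conv(Q)$.
This forces $\supp(y')\subseteq\supp(y)$.
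The notion is invariant under equivalence.
By Claim~\ref{claimSpaces}(b) it is also transitive: if $y$ is generated by $Q$ and every member of $Q$ is generated by $Q'$, then $y$ is generated by $Q'$.

\begin{CLAIM}\label{claimCombine}
If $k>w$ and $y^1,\dotsc,y^k$ are admissible, then some convex combination of them with all coefficients less than one is admissible.
\end{CLAIM}
\begin{proof}
Let $U_j:=\supp(y^j)$, and choose $z^j\in\Z^{U_j}$ with $y^j-z^j\in N_{U_j}$.
By Claim~\ref{claimSpaces}(a), we have $Az^j=(1,a_j)$ for some $a_j\in\Z_p^d$.
Take $n_1,\dotsc,n_k$ from~\eqref{eqWeakUse}, and set
\[
y:=\frac1p\sum_jn_jy^j,\qquad z:=\sum_jn_jz^j,\qquad U:=\supp(y).
\]
Then $z\in\Z^U$ and $y-z/p\in N_U$.
As $Az=0$, the vector $b:=M_Uz/p=M_Uy$ is integral.
The index of $M_U\Z^U$ in $\Z^{\dim W_U}$ divides a nonzero minor of $M_U$, so it is less than $p$ and hence coprime to $p$.
Thus, $pb\in M_U\Z^U$ implies $b\in M_U\Z^U$.
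In other words, $y$ is admissible.
\qed
\end{proof}

\begin{CLAIM}\label{claimHelly}
Let $Q=(y^1,\dotsc,y^k)$ be a list of $k>w$ admissible vectors, and let $Q_i$ be the list with the $i$-th member removed.
Then $\conv(Q)$ contains an admissible vector that is generated by every $Q_i$.
\end{CLAIM}
\begin{proof}
Suppose not, and choose a counterexample for which $\conv(Q)$ meets as few equivalence classes as possible.
For every $j$ and all convex coefficients $\lambda$,
\begin{equation}\label{eqExtreme}
y^j-\sum_l\lambda_ly^l\notin N_{\supp(y^j)}\qquad\text{if }\lambda_j<1.
\end{equation}
Otherwise, division by $1-\lambda_j$ would show that $y^j$ is generated by $Q_j$, and $y^j$ is a member of every other $Q_i$.

Call an admissible vector in $\conv(Q)$ \emph{new} if it is equivalent to no $y^j$.
New vectors exist by Claim~\ref{claimCombine} and~\eqref{eqExtreme}.
Choose a new vector $y$ that is generated by as many of the lists $Q_1,\dotsc,Q_k$ as possible, and choose $i$ such that $y$ is not generated by $Q_i$.
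Obtain $Q'$ from $Q$ by replacing $y^i$ with $y$.

All coefficients in a representation of $y$ are less than one.
Hence, every vector in $\conv(Q')$ has a representation with $\lambda_i<1$, and $\conv(Q')$ misses the class of $y^i$ by~\eqref{eqExtreme}.
By minimality, $\conv(Q')$ contains an admissible $y'$ that is generated by every $Q'_j$.
For $j\ne i$, every vector in $\conv(Q'_j)$ has a representation with $\lambda_j<1$, so $y'$ is not equivalent to $y^j$.
Thus, $y'$ is new.
It is generated by $Q'_i=Q_i$ and, by transitivity, by every $Q_j$ that generates $y$.
This contradicts the choice of $y$.
\qed
\end{proof}

We now construct the fractional solution.
Call $H\subseteq\{1,\dotsc,r\}$ \emph{light} if $\sum_{i\in H}u_i<1$.
For a light set $H$, let $\mathcal Y_H$ be the set of admissible vectors generated by the unit vectors indexed outside $H$.
No $w$ light sets cover $\{1,\dotsc,r\}$, so any $w$ of the sets $\mathcal Y_H$ have a unit vector in common.
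If $k>w$ and any $k-1$ of these sets intersect, then so do any $k$ of them.
Indeed, choose $y^j$ in all but the $j$-th set, and apply Claim~\ref{claimHelly} and transitivity.
By induction, some admissible $y$ lies in every $\mathcal Y_H$.
Set
\[
U:=\supp(y),\qquad K:=K_{j(U)},\qquad K':=K_{j(U)+1},\qquad \Delta:=(mK)^m.
\]
The minors of $M_U$ are at most $\Delta$ in absolute value, and $K'\ge4R^4\Delta$.
Consider the polytope of probability vectors
\[
F:=\{y'\in\R^U_{\ge0}:M_Uy'=M_Uy\}.
\]

We claim that some $y'\in F$ satisfies $y'\le u$.
Otherwise, the affine space $y+N_U$ misses the set $P$ of probability vectors in $\R^U$ that are bounded above by $u$.
By separation, some $\pi\in W_U$ satisfies $\pi^\top y'<\pi^\top y$ for all $y'\in P$; if $P$ is empty, take $\pi=0$.
The set $H:=\{i\in U:\pi_i\ge\pi^\top y\}$ supports no vector of $P$, so it is light.
As $y\in\mathcal Y_H$, some $\bar y\in F$ is supported in $U\setminus H$.
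This gives the contradiction $\pi^\top y=\pi^\top\bar y<\pi^\top y$.

For every $i\in U$, some vertex of $F$ has a positive $i$-th coordinate, because $y\in F$.
That coordinate is at least $1/\Delta$ by Cramer's rule.
Let $y''$ be the average of these $|U|\le R$ vertices, and define
\[
y^*:=\Bigl(1-\frac1{2R}\Bigr)y'+\frac1{2R}\,y''\in F.
\]
Then
\begin{equation}\label{eqInterior}
R^{-C}\le\frac1{2R^2\Delta}\le y^*_i\le u_i+\frac1R\qquad\forall~i\in U.
\end{equation}

It remains to round.
Let $\mathcal L:=\{v\in\Z^U:A_Uv=0\}$ and $\Lambda:=\mathcal L\cap N_U$.
Since $p\Z^U\subseteq\mathcal L$, the lattice $\Lambda$ spans $N_U$.

\begin{CLAIM}\label{claimCover}
Every point of $N_U$ is within Euclidean distance $Rp/K'$ of $\Lambda$.
\end{CLAIM}
\begin{proof}
We may assume that $N_U\ne\{0\}$.
The dual lattice $\Lambda^*$ is the orthogonal projection of $\mathcal L^*$ onto $N_U$.
Moreover, $p\mathcal L^*$ consists of the integer vectors that are congruent to some $\chi^\top A_U$.
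Write such a vector as $\nu+M_U^\top\mu$ with $\nu\in N_U$, and suppose that $\|\nu\|_2\le K'/2$.
Subtracting $M_U^\top\lfloor\mu\rfloor$ gives a vector in $p\mathcal L^*$ whose entries are at most $K'/2+mK\le K'<p/2$ in absolute value.
By Claim~\ref{claimSpaces}(c) it lies in $W_U$, so $\nu=0$.
Hence, every nonzero vector of $\Lambda^*$ is longer than $K'/(2p)$.

Banaszczyk's transference theorem~\cite{Ban} states that the covering radius of a lattice of rank $k$, multiplied by the length of a shortest nonzero dual vector, is at most $k/2$.
The claim follows because $k\le R$.
\qed
\end{proof}

Choose $z\in\Z^U$ with $y^*-z\in N_U$.
Its coordinates sum to one, so $Az=(1,g)$ for some $g\in\Z_p^d$.
Given $x\in\Z$, let $\lambda\in\Lambda$ be closest to $x(y^*-z)$, and set $v:=xz+\lambda$.
Then $\sum_iv_i=x$ and $\sum_iv_ig_i=xg$.
By Claim~\ref{claimCover} and~\eqref{eqInterior},
\[
|v_i-xy_i^*|\le\frac{Rp}{K'}\le\frac{p}{4R^3\Delta}\le\frac pR\cdot y^*_i\qquad\forall~i\in U,
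\]
as required.
\qed
\end{proof}

The proof of Theorem~\ref{thmSparse} starts from a supply of small flexible sequences.
Call a sequence $B$ \emph{$T$-thick} if every proper affine subspace of its affine hull contains at most $|B|/T$ terms.

\begin{lem}\label{lemThick}
Let $T\ge8$ and $b:=\lceil256\,dp\ln(p)/T\rceil$.
Let $B$ be a $T$-thick sequence in $\Z_p^d$ with $|B|\ge8b$, and let $g$ be one of its terms.
Then $B$ has a set of at most $4b$ terms such that every subsequence of $B$ containing them is $2b$-flexible with center $g$.
\end{lem}

\begin{proof}
Let $g+V$ be the affine hull of $B$.
The case $V=\{0\}$ is trivial.
Otherwise, $T\le p$ because $p$ parallel hyperplanes cover $g+V$.
Let $B'$ consist of at least half of the terms of $B$, and let $X\subseteq V$ with $0<|X|\le|V|/2$.
We first show that some difference $a$ of two terms of $B'$ satisfies
\begin{equation}\label{eqGrow}
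|(X+a)\setminus X|\ge\frac{T}{128p}\,|X|.
\end{equation}

Let $a$ be a uniformly random term of $B'$ minus a fixed term of $B'$.
Independently, let $j$ be uniform in $\{0,\dotsc,J-1\}$, where $J:=\lceil16p/T\rceil$.
Consider a nonzero linear form $\chi$ on $V$.
At most $T/4$ residues have a representative of absolute value less than $T/16$, and $\chi(a)$ equals each residue with probability at most $2/T$.
For any other value of $\chi(a)$, summing the geometric series gives
\[
\bigl|\mathbb E_j\,e^{2\pi\mathrm{i}j\chi(a)/p}\bigr|\le\frac{8p}{JT}\le\frac12.
\]
Hence, $|\mathbb E_{a,j}\,e^{2\pi\mathrm{i}j\chi(a)/p}|\le3/4$.
By Parseval's identity,
\[
\mathbb E\,|X\cap(X+ja)|\le\frac{|X|^2}{|V|}+\frac34\Bigl(|X|-\frac{|X|^2}{|V|}\Bigr)\le\frac78|X|.
\]
Thus, some $a$ and some $j<16p/T$ satisfy
\[
|X|/8\le|(X+ja)\setminus X|\le j\cdot|(X+a)\setminus X|,
\]
which proves~\eqref{eqGrow}.

Start with $X=\{0\}$.
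While $|X|\le|V|/2$, choose a pair of unused terms whose difference $a$ satisfies~\eqref{eqGrow}, and replace $X$ by $X\cup(X+a)$.
This stops within $b$ steps because $(1+T/(128p))^b\ge p^d$.
Run the procedure a second time on the unused terms.
At least $|B|/2$ terms remain unused throughout.
Two subsets of $V$ of size greater than $|V|/2$ have sumset $V$.
So we obtain $b'\le2b$ disjoint pairs whose differences have every element of $V$ as a subset sum.

Let $B''$ be a subsequence containing these pairs, and let $2b\le x\le|B''|-2b$.
Fix $x-b'$ terms of $B''$ outside the pairs, and add one term from each pair in all possible ways.
The resulting sums fill a coset of $V$.
As each is a sum of $x$ elements of $g+V$, this coset contains $xg$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmSparse}]
Take $C$ from Lemma~\ref{lemProx}, and set
\[
c:=\tfrac12(3C+5)^{-4d},\qquad \tau:=p^{1-c},\qquad R_j:=p^{2c(3C+5)^j}\quad(0\le j\le4d).
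\]
Note that $R_{4d}=p$.
We show that every sequence of length $\ell\in[\tau,4^dp]$ contains a $\tau$-flexible subsequence of length at least $\ell/(8w)$.
This suffices.
After $O_d(\log p)$ removals of such subsequences, fewer than $\tau$ terms remain, and these form a $\tau$-flexible sequence vacuously.

We refine the trivial partition of the sequence in stages $j=0,\dotsc,4d-1$.
At the start of stage $j$ there are at most $R:=R_j$ parts, and we set $T:=R^{3C+2}$.
Each of these parts is treated as follows.
While it has at least $p/R^2$ terms and is not $T$-thick, we split off, as a new part, its terms in a subspace that violates thickness.
We call what is left its \emph{remainder}.
Every new part has more than $p/(R^2T)$ terms.
Hence, the stage ends with at most $R+4^dR^2T\le R_{j+1}$ parts.

Whenever a term is split off, the affine dimension of its part drops.
So each term is split off at most $d$ times, and in some stage at most $\ell/4$ terms are split off.
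Fix this stage, together with its $R$ and $T$.
Let $B_1,\dotsc,B_r$ be its remainders of length at least $p/R^2$.
They are $T$-thick, $r\le R$, and
\[
\sum_i|B_i|\ge\frac{3\ell}{4}-\frac pR\ge\frac{\ell}{2}.
\]
Choose a term $g_i$ of each $B_i$, and set $u_i:=2w|B_i|/\ell$.
Then $\sum_iu_i\ge w$, and $u_i\ge R^{-3}$ for large $p$.
As $R^{3C+5}\le p$, we may apply Lemma~\ref{lemProx} with $R^3$ in place of $R$.
We obtain $g$, $y^*$ and $U$ with $R^{-3C}\le y_i^*\le2u_i$ for $i\in U$.

Set $\ell':=\ell/(8w)$, and let $b$ be as in Lemma~\ref{lemThick}.
Since $R\ge p^{2c}$, for large $p$ we have
\begin{equation}\label{eqRoom}
4b\le\frac pR\cdot y^*_i\le\ell'y_i^*\le\frac{|B_i|}{2}\qquad\forall~i\in U.
\end{equation}
By Lemma~\ref{lemThick}, each $B_i$ with $i\in U$ has a subsequence $B_i'$ of length $\lceil\ell'y_i^*\rceil$ that is $2b$-flexible with center $g_i$.
Their union $B'$ satisfies $\ell'\le|B'|\le\ell'+R$.

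Let $\tau\le x\le|B'|-\tau$, and take $v$ from Lemma~\ref{lemProx}.
For large $p$ we have $\tau\ge R+2p/R$.
Together with~\eqref{eqRoom}, this gives
\[
2b\le\Bigl(x-\frac p{R^3}\Bigr)y_i^*\le v_i\le\Bigl(x+\frac p{R^3}\Bigr)y_i^*\le\Bigl(\ell'-\frac pR\Bigr)y_i^*\le|B_i'|-2b.
\]
Hence, $v_ig_i$ is a sum of $v_i$ terms of $B_i'$.
Summing over $U$ shows that $xg$ is a sum of $x$ terms of $B'$.
Thus, $B'$ is $\tau$-flexible with center $g$.
\qed
\end{proof}

\section{Results on zero-sums}\label{secZero}

\begin{proof}[of Theorem~\ref{thmMain}]
Set $\kappa:=\binom{2d}{d}=2\binom{2d-1}{d}$.
If $n$ is prime, then the bound is Lemma~\ref{lemGeneric} with $t=d$.
For composite $n$ we use the standard induction~\cite{EGZ,Harborth}.

Let $n=n_1n_2$ with $n_1,n_2\ge2$, and lift the sequence to $\Z^d$.
Its length is
\[
\kappa(n-1)+1=n_1\cdot\kappa(n_2-1)+\kappa(n_1-1)+1.
\]
By the bound for $n_1$, we can successively remove $\kappa(n_2-1)+1$ groups of $n_1$ terms, each with sum in $n_1\Z^d$.
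Divide these sums by $n_1$ and apply the bound for $n_2$.
This selects $n_2$ groups whose union consists of $n$ terms with sum in $n\Z^d$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmPower}]
The lower bound is~\eqref{eqWeak}.
For the upper bound, we may assume that $p$ is large.
Take $C$ from Lemma~\ref{lemProx} and $c$ from Theorem~\ref{thmSparse}, and set
\[
\gamma:=\frac{c}{4C},\qquad R:=p^{2\gamma},\qquad \tau:=p^{1-c}.
\]
Consider a sequence of length $\lceil wp+p^{1-\gamma}\rceil\le4^dp$.
Partition it into $O_d(\log p)$ subsequences that are $\tau$-flexible.
Let $B_1,\dotsc,B_r$ be those of length at least $4p/R$, let $g_1,\dotsc,g_r$ be their centers, and set $u_i:=|B_i|/p-4/R$.
Then $r\le R$, $R^C=p^{c/2}<p$, and
\[
\sum_iu_i\ge w+p^{-\gamma}-O_d(p^{-2\gamma}\log p)\ge w.
\]
Lemma~\ref{lemProx} with $x=p$ gives $v\in\Z^U$ with $\sum_iv_i=p$ and $\sum_iv_ig_i=0$.
For $i\in U$, it also gives
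\[
\tau\le\Bigl(p-\frac pR\Bigr)R^{-C}\le v_i\le pu_i+\frac{2p}{R}\le|B_i|-\tau.
\]
Therefore, $v_ig_i$ is a sum of $v_i$ terms of $B_i$.
Together, these are $p$ terms with sum zero.
\qed
\end{proof}

\begin{proof}[of Corollary~\ref{corFixed}]
Apply Lemma~\ref{lemGeneric} with $t=\lfloor d(p-1)/p\rfloor+1$.
For $0<z\le1$, every $\alpha$ counted by $S_t$ contributes at least $z^{d(p-1)/p}$ to the expansion of $(1+z+\dotsb+z^{p-1})^d$.
Hence, $S_t\le\Gamma_p^{\,d}$.
Taking $z=1/2$ shows that $\Gamma_p<4$.
\qed
\end{proof}

The last proof follows that of Lemma~\ref{lemGeneric}, but it keeps track of several lengths at once.

\begin{proof}[of Corollary~\ref{corLong}]
Set $t:=\lfloor2d/(k+1)\rfloor+1$ and $L:=(k+1)p-1$.
Split the sequence into two halves, each of length at least $(k+1)pS_t$.
Apply Lemma~\ref{lemBases} to one half, and write $h_i=1+f_i$.
For $0\le j\le k$, let $E_j$ and $F_j$ be the coefficients of $[0]$ in $e_{jp}(h_1,\dotsc,h_L)$ and $e_{jp}(f_1,\dotsc,f_L)$, respectively.
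If $E_j\ne0$, then this half has $jp$ terms with sum zero.

By Lucas's theorem, $\binom{L-u}{L-jp}$ vanishes modulo $p$ unless $u=ip$ for some $i$, in which case it is congruent to $\binom{k-i}{k-j}$.
Thus,~\eqref{eqExpand} yields
\[
E(z):=\sum_{j=0}^kE_jz^j=\sum_{i=0}^kF_i\,z^i(1+z)^{k-i}.
\]
If $i\ge(k+1)/2$, then $ipt>dp$, so $F_i=0$ by~\eqref{eqIdeal}.
Hence, $-1$ is a root of $E$ of multiplicity at least $\mu:=\lceil k/2\rceil$.
It follows that
\[
\sum_{j=0}^k(-1)^jE_j\,j^l=0\qquad\forall~l\in\{0,\dotsc,\mu-1\}.
\]
We have $E_0=1$, and $0,\dotsc,k$ are distinct modulo $p$.
By the Vandermonde determinant, at least $\mu+1$ of the $E_j$ are nonzero.

So each half contains zero-sums of length $jp$ for at least $\mu+1$ values $j\in\{0,\dotsc,k\}$.
As $2(\mu+1)>k+1$, there is a $j$ such that the first half realizes $j$ and the second half realizes $k-j$.
The union of these two zero-sums has $kp$ terms.
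\qed
\end{proof}

\end{document}
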